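# An inverse theorem for the directional uniformity norms on abelian groups of bounded exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H_1,\dots,H_k$ be arbitrary subgroups of a finite abelian group of exponent dividing $q$. We show that a bounded function with large directional Gowers norm along these subgroups correlates with a product $e(P_1)\cdots e(P_k)$, where $P_t$ is a polynomial of degree $O_{q,k}(1)$ on each coset of $H_t$. No independence or splitting hypothesis is made on the subgroups. We deduce a structure theorem for the box seminorms of actions of countable abelian groups of bounded exponent. We also show that the bound on the exponent cannot be dropped, even for $k=3$, in contrast with the classical Gowers norms.

## 1. Introduction

### 1.1. Directional uniformity norms

Put $\mathbb T=\mathbb R/\mathbb Z$ and $e(\theta)=e^{2\pi i\theta}$. On an abelian group we write $T_hf(x)=f(x+h)$, $\Delta_hf=\bar f\,T_hf$ and $\partial_hP=T_hP-P$.

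**Definition 1.1** (Directional norms). Let $G$ be a finite abelian group and let $\mathbf H=(H_1,\dots,H_k)$ be a list of subgroups, with repetitions allowed. For $f:G\to\mathbb C$ set
$$\|f\|_{\mathbf H}=\Big(\mathbb E_{x\in G,\,h_1\in H_1,\dots,h_k\in H_k}\Delta_{h_1}\cdots\Delta_{h_k}f(x)\Big)^{1/2^k}.$$

**Definition 1.2** (Polynomials along a subgroup). A map $P$ from $G$ to an abelian group is a *polynomial of degree $\le m$ along $H$* if $\partial_{h_0}\cdots\partial_{h_m}P=0$ for all $h_0,\dots,h_m\in H$. Its restrictions to different cosets of $H$ may be unrelated. When $H=G$ we omit "along $H$".

If every $H_t$ equals $G$, then $\|\cdot\|_{\mathbf H}$ is the Gowers norm $U^k$. If the $H_t$ are independent it is a box norm, whose inverse theorem is elementary. The intermediate cases control multidimensional patterns. For instance, axis-parallel squares lead to the directions $(1,0)$, $(0,1)$, $(1,\pm1)$.

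The same formula defines seminorms for a measure-preserving action of a countable abelian group, with limits along Følner sequences in place of averages [H]. Each seminorm has a characteristic factor $Z_{\mathbf H}$: a bounded function has seminorm zero exactly when it is orthogonal to $Z_{\mathbf H}$.

### 1.2. Earlier work

For equal subgroups the inverse problem is solved. Bergelson, Tao and Ziegler [BTZ] showed that the characteristic factors of $\mathbb F_p^\omega$-actions are generated by phase polynomials of bounded degree. Tao and Ziegler [TZ1, TZ2] obtained the inverse theorem over $\mathbb F_p^n$. Jamneshan, Shalom and Tao [JST] treated groups of bounded exponent, and Candela, González-Sánchez and Szegedy [CGS] treated all finite abelian groups using nilsequences.

Austin [A2] raised the inverse problem for general lists and analysed the functions of norm equal or close to $1$. Milićević [M] stated an inverse conjecture over $\mathbb F_p^n$, in terms of polynomials along sums of the $H_t$. He solved the case of independent subspaces spanning $G$ together with at most $p$ copies of $G$. For $\mathbb Z^d$-actions, Austin [A1] described characteristic factors for three directions in $\mathbb Z^2$ after passing to an extension, and Leng [L] treated independent directions together with copies of the whole group. Tao and Ziegler [TZ3] point out the lack of a structural description of $Z_{\mathbf H}$ in general.

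### 1.3. Main results

**Theorem 1.3** (Inverse theorem). *For all $q,k\ge1$ there is $m=m(q,k)$, and for every $\delta>0$ there is $c=c(q,k,\delta)>0$, with the following property. Let $G$ be a finite abelian group with $qG=0$, let $H_1,\dots,H_k$ be subgroups, and let $f:G\to\mathbb C$ satisfy $|f|\le1$ and $\|f\|_{\mathbf H}\ge\delta$. Then there are $P_t:G\to\mathbb T$, polynomial of degree $\le m$ along $H_t$, such that*
$$\big|\mathbb E_{x\in G}f(x)\,e(-P_1(x)-\dots-P_k(x))\big|\ge c .$$

**Remark 1.4.** Conversely, this conclusion gives $\|f\|_{\mathbf H'}\ge c$, where $\mathbf H'$ repeats each $H_t$ $m+1$ times. Indeed, multiplication by $e(P_t)$ preserves $\|\cdot\|_{\mathbf H'}$, and this norm dominates the mean.

A *phase polynomial of degree $\le m$ along $H$* on a measure-preserving system is a function $\phi$ with $|\phi|=1$ and $\Delta_{h_0}\cdots\Delta_{h_m}\phi=1$ for all $h_i\in H$.

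**Theorem 1.5** (Structure of box factors). *Let $\Gamma$ be a countable abelian group with $q\Gamma=0$, and let $H_1,\dots,H_k$ be subgroups. Every measure-preserving $\Gamma$-system on a standard probability space has an extension in which $Z_{\mathbf H}$ is contained in the factor generated by the phase polynomials of degree $\le m(q,k)$ along $H_1,\dots,H_k$.*

For equal subgroups the degree does not depend on the exponent. For general lists it must.

**Theorem 1.6** (The exponent matters). *Let $p>m$ be an odd prime and let $n\ge1$. There are a group $G$ of exponent $p^2$, subgroups $H_1,H_2,H_3$, and a function $f$ with $|f|=1$ and $\|f\|_{\mathbf H}=1$, such that*
$$|\mathbb E f\,e(-P_1-P_2-P_3)|\le p^{-n/2}$$
*whenever each $P_t$ is a polynomial of degree $\le m$ along $H_t$.*

**Remark 1.7.** Our proof gives no bound for $c$, and we do not determine the least $m$. In particular we do not obtain the degrees predicted in [M]. The inverse problem for unbounded exponent is not solved here; Theorem 1.6 shows that it needs a different class of obstructions.

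### 1.4. An example

We prove Theorem 1.6. Let $H=(\mathbb Z/p^2\mathbb Z)^n$ and $K=pH\cong\mathbb F_p^n$, and put
$$G=H^3/\{(x_1,x_2,x_3)\in K^3:x_1+x_2+x_3=0\}.$$
Let $H_t$ be the image of the $t$-th factor. The three copies of $K$ have the same image, which we also call $K$. Choose a map $\rho:H\to K$ with $\rho(u+x)=\rho(u)+x$ for $x\in K$. Let $Q(x)=\frac1p\sum x_i^2$ on $\mathbb F_p^n$, and set
$$f(u_1,u_2,u_3)=e\big(Q(\rho(u_1)+\rho(u_2)+\rho(u_3))\big).$$
This is well defined on $G$. It is a product of unimodular functions of at most two of the $u_t$, so $\|f\|_{\mathbf H}=1$.

On polynomials of degree $<p$ on $H$, the binomial theorem gives $\partial_{pa}=p\,\partial_aU_a$, where $U_a$ is a unipotent operator commuting with translations. Since $\partial_{p^2a}=0$, we get $p^2\partial_a=0$, and hence $\partial_{pa}\partial_{pb}=0$. So each $P_t$ is affine on every coset of $K$. The average of $f\,e(-P_1-P_2-P_3)$ over such a coset is a Gauss sum of modulus $p^{-n/2}$. $\square$

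By Theorem 2.2 below, nilsequences of step $\le m$ and bounded complexity on the cosets of the $H_t$ do no better as $n\to\infty$.

### 1.5. Overview of the structure of the paper

We pass to an ultraproduct in Section 2 and then make a series of reductions. Section 3 reduces to *pure* functions, whose $k$-fold derivative depends only on lower order data at the vertices of the cube. Section 4 reduces their analysis to the exactness of certain cochain complexes. Section 5 removes, by resampling, all data not structured along every direction of the complex. What remains is a statement about the cohomology of a single group, proved in Section 6. Section 7 deduces Theorem 1.5. Appendix A contains a stability theorem for cocycles, and Appendix B the polynomial algebra.

Several ideas come from earlier work.

- Section 3 adapts the Furstenberg–Zimmer theory [F] and Host and Kra's proof that their structure groups are abelian [HK].
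- The use of group cohomology for these equations is due to Austin [A2]. Lemma A.1 extends the principle, used by Austin and Moore [AM], that small group cocycles are coboundaries.
- Appendix B follows the regularisation arguments of [BV, GT, KL], vertical differentiation as in [BTZ], and a connectivity argument of Dold–Puppe type [DP].

## 2. Characteristic factors on limit groups

Fix $q$. In Sections 2–6 a *group* is an ultraproduct of finite abelian groups killed by $q$, with its Loeb measure. Subgroups and polynomials are internal. We use Fubini's theorem for Loeb measure and internal lifts of measurable functions freely; see [ES]. A *factor* is a translation-invariant $\sigma$-algebra, modulo null sets. A quantity is *bounded* if it is bounded in terms of $q$ and the lengths, degrees and orders in the hypotheses.

A *dual function* for $\mathbf H$ is a function $\mathbb E_h\prod_{\omega\in\{0,1\}^k\setminus0}f_\omega(x+\omega\cdot h)$ with the $f_\omega$ bounded.

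**Lemma 2.1** (Basic facts). *Let $\mathbf H$ be a list of subgroups of $G$.*

1. *There is a factor $Z(\mathbf H)$ such that $\|f\|_{\mathbf H}=0$ if and only if $\mathbb E(f|Z(\mathbf H))=0$. The dual functions span a dense subspace of $L^2(Z(\mathbf H))$. Sublists give smaller factors.*
2. *The operator $\mathbb E(\cdot|Z(\mathbf H))$ preserves $L^\infty(Y)$ for every factor $Y$.*
3. *Let $Y$ be a finite join of factors of the form $Z(\mathbf H)$, let $\Omega$ be a group, and let $\tilde Y$ be the corresponding join on $G\times\Omega$. Then $\mathbb E(\phi|\tilde Y)(\cdot,w)=\mathbb E(\phi(\cdot,w)|Y)$ for almost every $w$.*

*Proof.* (1) Let $\pi(x,h)=x+\sum h_t$ on $G\times\prod H_t$. Let $\mathcal C$ be generated by the functions independent of some $h_t$. By Cauchy–Schwarz and Fubini, $\|f\|_{\mathbf H}=0$ exactly when $f\circ\pi\perp\mathcal C$. As $\mathcal C$ is translation-invariant, $\mathbb E(f\circ\pi|\mathcal C)$ is invariant under $\ker\pi$ and descends to $G$. So $Z(\mathbf H)=\{E:\pi^{-1}E\in\mathcal C\}$ works. The other claims follow from the Cauchy–Schwarz–Gowers inequality and monotonicity of the norms.

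(2) Dual functions of $Y$-measurable functions are $Y$-measurable. So if $f\in L^\infty(Y)$, then $f-\mathbb E(f|Y\cap Z(\mathbf H))$ is orthogonal to its own dual function, and has norm zero.

(3) Slices of dual functions are dual functions, so it suffices to treat $\phi\perp\tilde Y$. Suppose the claim fails. Then, on an internal set of $w$ of positive measure, $\phi(\cdot,w)$ has correlation at least some $\varepsilon>0$ with a product of a fixed number of dual functions of $1$-bounded functions. Choosing these internally in $w$ contradicts $\phi\perp\tilde Y$. $\square$

Write $\mathcal Z^s(H)=Z(H,\dots,H)$, with $s+1$ copies of $H$. We use two results from the literature.

**Theorem 2.2** ([JST]). *For $s\ge1$ and $\delta>0$ there is $c>0$ such that every $1$-bounded function with $U^{s+1}$ norm greater than $\delta$, on a finite abelian group killed by $q$, has correlation at least $c$ with $e(P)$ for a polynomial $P$ of degree $\le s$.*

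Applying this on each coset shows that $\mathcal Z^s(H)$ is generated by the polynomials of degree $\le s$ along $H$.

**Theorem 2.3** (Concatenation, [TZ3, Theorem 1.16]). *$Z(\mathbf H)\cap Z(\mathbf H')\subset Z((H_i+H'_j)_{i,j})$.*

The cited theorem covers separable systems for countable groups that are unions of finite subgroups. To transfer it, note that $\|f\|_{\mathbf H}$ is the infimum of the norms along finite subgroups of the $H_t$; one may take subgroups generated by many random elements. Given $f$, a countable closure argument then yields a countable subgroup $\Gamma$ and a separable $\Gamma$-invariant $\sigma$-algebra containing $f$ with the following properties:

- it is stable under the three conditional expectations involved;
- on it the three seminorms agree with those of the $\Gamma$-action, each subgroup being replaced by its intersection with $\Gamma$;
- $(H_i+H_j')\cap\Gamma=H_i\cap\Gamma+H'_j\cap\Gamma$ for all $i,j$.

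The cited theorem applies to this system.

**Theorem 2.4** (First reduction). *There is $m=m(q,k)$ such that $Z(\mathbf H)\subset\bigvee_t\mathcal Z^m(H_t)$.*

This is equivalent to Theorem 1.3, with the same $m$. An ultraproduct of counterexamples to Theorem 1.3 would have nonzero norm and be orthogonal to the join. Conversely, Theorem 1.3 shows that bounded functions orthogonal to the join have norm zero. Theorem 1.3 for general $G$ follows from the case $G=\sum H_t$ by working on each coset of $\sum H_t$ and adjusting constant terms. So we may assume $G=\sum H_t$ in Theorem 2.4.

Let $K_1,\dots,K_r$ be the distinct members of $\mathbf H$, and write $H_t=K_{\tau(t)}$. The case $r=1$ is trivial. We assume $r\ge2$, and assume inductively that Theorem 2.4 holds, on every group, for

- all lists with fewer than $r$ distinct members, and
- all lists of length less than $k$ with at most $r$ distinct members.

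## 3. Reduction to pure functions

Let $Y=\bigvee_tZ(\mathbf H\setminus t)$, where $\mathbf H\setminus t$ omits the $t$-th entry. By induction, $Y\subset\bigvee_t\mathcal Z^s(H_t)$ for a bounded $s$.

**Definition 3.1** (Pure functions). A measurable $F:G\to\mathbb T$ is *pure* if $(x,h)\mapsto\partial_{h_1}\cdots\partial_{h_k}F(x)$ is measurable with respect to the $\sigma$-algebra $Y^{[k]}$ generated by the pullbacks of $Y$ under the $2^k$ maps $(x,h)\mapsto x+\omega\cdot h$.

**Proposition 3.2.** *$Z=Z(\mathbf H)$ is contained in the factor generated by $Y$ and the pure functions.*

*Proof.* By a *module* we mean a closed translation-invariant $L^\infty(Y)$-submodule of $L^2(Z)$. It has *rank $n$* if it has a basis of $n$ elements that is orthonormal conditionally on $Y$.

*Step 1: modules of finite rank span $L^2(Z)$.* Put $G_t=H_1+\dots+H_t$. Suppose $\phi\in L^2(Z)$ satisfies
$$\mathbb E(\phi\,\overline{T_gf}\,|\,Y)=0\quad\text{for almost every }g\in G_t,\text{ for each }f\in L^\infty(Z).\tag{3.1}$$
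Every dual function can be written as $\mathbb E_{h\in H_t}y_hT_hf'$, where $f'\in L^\infty(Z)$ and each $y_h$ is a dual function for $\mathbf H\setminus t$. As dual functions span a dense subspace, (3.1) also holds with $G_{t-1}$ in place of $G_t$. Descending to $G_0=0$ gives $\phi=0$. Hence the positive operators
$$B_f\phi=\mathbb E_{g\in G}\,\mathbb E(\phi\,\overline{T_gf}|Y)\,T_gf$$
have no common kernel. The measurability in $g$ needed here comes from Lemma 2.1(3).

Each $B_f$ commutes with translations and with $L^\infty(Y)$, so its spectral subspace for $[\varepsilon,\infty)$ is a module. By the conditional Bessel inequality, the local rank of this module is at most $\|f\|_\infty^2/\varepsilon$. The local rank is translation-invariant, hence constant. This proves the claim. Every module of finite rank is a sum of irreducible ones.

*Step 2: irreducible modules have rank one.* Let the column vector $\vec f$ be an orthonormal basis of an irreducible module of rank $n$. Then $T_g\vec f=\Lambda_g\vec f$, where $\Lambda_g=\mathbb E(T_g\vec f\,\vec f^{\,*}|Y)$ is unitary. In particular $|\vec f|$ is constant. By Lemma 2.1(3), $\Lambda$ has a version that is jointly measurable in $g$ and $x$.

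For a generic $x_0$ put $\Phi(x)=\Lambda_{x-x_0}(x_0)$. The cocycle identity gives $T_g\Phi=\Lambda_g\Phi$ for almost every $g$, and hence for every $g$. So $\vec f=\Phi v$ for a constant vector $v$.

For a constant Hermitian matrix $M$, the matrix $E=\mathbb E(\Phi M\Phi^*|Y)$ satisfies $T_gE=\Lambda_gE\Lambda_g^*$. Its eigenvalues are therefore constant, and its spectral projections cut out submodules. By irreducibility and linearity,
$$\mathbb E(\Phi M\Phi^*|Y)=\tfrac1n(\operatorname{tr}M)\,\mathrm{Id}\quad\text{for all }M.\tag{3.2}$$

Let $u=(1,0,\dots,0)$. For vectors $(v_\omega)_{\omega\in\{0,1\}^k}$, let $B((v_\omega))$ be the Gowers inner product along $\mathbf H$ of the functions $u\Phi v_\omega$. Let $\epsilon_t$ be the $t$-th neighbour of the vertex $0$. For fixed $h_t$, the remaining average is a Gowers inner product along $\mathbf H\setminus t$ with first entry
$$u\,\Phi\,v_0v_{\epsilon_t}^*\,\Phi^*\,\Lambda_{h_t}^*u^*.$$
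By (3.2) this is orthogonal to $Y$ if $v_0\perp v_{\epsilon_t}$, and then $B=0$.

If $n\ge2$ and $v_{\epsilon_1},v_{\epsilon_2}$ are not parallel, their orthogonal complements span $\mathbb C^n$. By linearity in $v_0$ and continuity, $B$ then vanishes identically. This is impossible, since $u\Phi v$ is a nonzero element of $L^\infty(Z)$. So $n=1$.

*Step 3: generators of rank one are pure.* Let $f=e(F)$ generate a module of rank one, and put $\Theta=\Delta_{h_1}\cdots\Delta_{h_k}f(x)$. A translation of $G\times\prod H_t$ translates each vertex of the cube. So it multiplies $\Theta$ by a unimodular $Y^{[k]}$-measurable function. Hence $\bar\Theta\,\mathbb E(\Theta|Y^{[k]})$ is translation-invariant, and so constant. The constant is nonzero because $\mathbb E\Theta=\|f\|_{\mathbf H}^{2^k}\ne0$. Thus $\Theta$ is $Y^{[k]}$-measurable. $\square$

It remains to show that each pure function is measurable with respect to $\bigvee_t\mathcal Z^m(H_t)$ for a bounded $m$.

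## 4. Reduction to an exactness statement

For $\mathbf a=(a_1,\dots,a_k)$ with $a_t\ge0$, let $C_{\mathbf a}=G\times\prod_tH_t^{a_t}$. We view a point of $C_{\mathbf a}$ as the family of *vertices*
$$x+\sum_th_{t,i_t},\qquad 0\le i_t\le a_t,\quad h_{t,0}=0.$$
Deleting one index in slot $t$ is a surjective homomorphism between two such groups. Let $d_t$ be the alternating sum of the pullbacks by these deletions.

Let $\mathcal F(C)$ denote the measurable functions $C\to\mathbb T$ modulo null sets. The groups $\mathcal F(C_{\mathbf a})$ with the maps $d_t$ form a multicomplex. For a subquotient $\mathcal M$ of it and $A\subset[k]$, let $\mathcal M[A]$ be the total complex formed from those $\mathbf a$ supported in $A$.

Let $I\subset[r]$ be nonempty, and let $\mathbf a|I$ be obtained by setting $a_t=0$ whenever $\tau(t)\notin I$. An *$I$-face* is a map $C_{\mathbf a}\to C_{\mathbf a|I}$ that keeps a single index in each such slot. Put
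$$M_I=\Big(\sum_{i\in I}K_i\Big)\times\prod_{\tau(t)\in I}H_t^{a_t}\ \le\ C_{\mathbf a|I}.$$

**Definition 4.1** (Structured cochains). Let $\mathcal S$ be an upward closed family of nonempty subsets of $[r]$. Let $\mathcal A^s_{\mathcal S}$ be the $\sigma$-algebra on $C_{\mathbf a}$ generated by the pullbacks of $\mathcal Z^s(M_I)$ under all $I$-faces, for $I\in\mathcal S$. Let $\mathcal U_{\mathcal S}$ consist of the elements of $\mathcal F$ that are $\mathcal A^s_{\mathcal S}$-measurable for some $s$; such an element has *order $\le s$*. Write $\mathcal U$ when $\mathcal S$ contains all nonempty sets.

Deletions pull back $\mathcal A^s_{\mathcal S}$ into $\mathcal A^s_{\mathcal S}$, so $\mathcal U_{\mathcal S}$ is a submulticomplex. On $C_0=G$, the elements of $\mathcal U$ of order $\le s$ are those measurable with respect to $\bigvee_t\mathcal Z^s(H_t)$.

Exactness is always meant with bounds. That is, $\mathcal M/\mathcal M'$ is *exact* if each $b\in\mathcal M$ with $db\in\mathcal M'$ can be written as $db'+u$, with $b'\in\mathcal M$ and $u\in\mathcal M'$. The orders of $b'$ and $u$, where defined, must be bounded in terms of $q$, $k$, the degree of $b$, and the orders of $b$ and $db$, where defined. The diagram chases below have bounded length, so they respect this convention.

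**Theorem 4.2** (Second reduction). *For every nonempty $A\subset[k]$, the complex $(\mathcal F/\mathcal U)[A]$ is exact.*

*Proof of Theorem 2.4 assuming Theorem 4.2.* Put $\mathcal E=\mathcal F/\mathcal U$. For disjoint $A,B$, let $\mathcal E[A,B]$ be the subcomplex of $\mathcal E[A\cup B]$ in which $a_t\ge1$ for $t\in B$. For $t\notin A\cup B$ we have a short exact sequence
$$0\to\mathcal E[A,B\cup\{t\}]\to\mathcal E[A\cup\{t\},B]\to\mathcal E[A,B]\to0 .$$
By induction on $|B|$, the complex $\mathcal E[A,B]$ is exact whenever $A\ne\emptyset$.

Let $F$ be pure. Then $d_1\cdots d_kF$ lies in $\mathcal U$ and has bounded order. If $d_1\cdots d_jF$ vanishes in $\mathcal E$, then $d_1\cdots d_{j-1}F$ is a cocycle of lowest degree in $\mathcal E[\{j\},[j-1]]$, so it vanishes too. Descending to $j=1$ shows that $F\in\mathcal U$, with bounded order. Now apply Proposition 3.2. $\square$

Theorem 4.2 follows from the next two propositions.

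**Proposition 4.3** (Resampling). *Let $I$ be minimal in $\mathcal S$, put $\mathcal S'=\mathcal S\setminus\{I\}$, and suppose $\tau(t)\notin I$. With the other coordinates of $\mathbf a$ fixed, the complex $(\mathcal U_{\mathcal S}/\mathcal U_{\mathcal S'},d_t)$ is exact in every degree $a_t\ge0$.*

**Proposition 4.4** (A single sum of subgroups). *Let $A\ne\emptyset$, $J=\tau(A)$ and $\mathcal N=\mathcal U_{\{I:I\supset J\}}$. Then $(\mathcal F/\mathcal N)[A]$ is exact.*

*Proof of Theorem 4.2 assuming these.* Start with the family of all nonempty sets, and remove, one at a time, minimal members that do not contain $J$. At each step some $t\in A$ has $\tau(t)\notin I$. So $(\mathcal U_{\mathcal S}/\mathcal U_{\mathcal S'})[A]$ has exact rows and is exact. Hence $(\mathcal U/\mathcal N)[A]$ is exact, and Proposition 4.4 finishes the proof. $\square$

## 5. Resampling

We prove Proposition 4.3. Write $C_\ell$ for $C_{\mathbf a}$ with $a_t=\ell$. Its points are tuples $(y_0,\dots,y_\ell)$ of points of $C_0$ that differ by translations by $H_t$. The group $C^*=C_{\mathbf a|I}$ does not depend on $\ell$, and each $I$-face of $C_\ell$ factors through exactly one $y_i$.

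Let $b\in\mathcal U_{\mathcal S}(C_n)$ and $db\in\mathcal U_{\mathcal S'}$ both have order $\le s$. Only countably many sets are needed to generate $b$. So there is a $\mathcal Z^s(M_I)$-measurable $\xi:C^*\to[0,1]$ such that $b$ is measurable with respect to $\mathcal A^s_{\mathcal S'}$ and the functions $\xi\circ\varphi$, where $\varphi$ ranges over the $I$-faces.

Let $N$ be $s+1$ plus the number of $I$-faces of $C_{n+1}$. Let $\mathbf L$ list $N$ copies of each $K_j$ with $j\notin I$, regarded as a subgroup of the first coordinate of $C^*$. Put
$$\mathcal D=\mathcal Z^s(M_I)\cap Z(\mathbf L).$$
By Lemma 2.1(2), the conditional law $\nu$ of $\xi$ given $Z(\mathbf L)$ is $\mathcal D$-measurable. Let $\mathcal X_\ell$ be the $\sigma$-algebra on $C_\ell$ generated by $\mathcal A^s_{\mathcal S'}$ and the pullbacks of $\mathcal D$ under the $I$-faces.

**Lemma 5.1.** *Let $\ell\le n+1$.*

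1. *$\mathcal X_\ell\subset\mathcal A^{s'}_{\mathcal S'}$ for a bounded $s'$.*
2. *Given $\mathcal X_\ell$, the variables $\xi\circ\varphi$ are independent, with laws $\nu\circ\varphi$.*

*Proof.* (1) By Theorem 2.3, $\mathcal D$ lies in the factor of a bounded list of subgroups $M_I+K_j$ with $j\notin I$. This list has fewer than $r$ distinct members. By induction, $\mathcal D\subset\bigvee_{j\notin I}\mathcal Z^{s'}(M_I+K_j)$.

An $I$-face is an $(I\cup\{j\})$-face followed by a map that sends $M_{I\cup\{j\}}$ into $M_I+K_j$. Since $I\cup\{j\}\in\mathcal S'$, the claim follows.

(2) Fix an $I$-face $\varphi_0$ and a bounded $\psi$ with $\mathbb E(\psi|Z(\mathbf L))=0$. It suffices to show that $\psi\circ\varphi_0$ is orthogonal to each product $\chi$ of bounded functions of the other $I$-faces and an $\mathcal A^s_{\mathcal S'}$-measurable function. Indeed, $\mathcal D$-measurable functions of $\varphi_0$ can be absorbed into $\psi$, and we can then replace functions of the $\xi\circ\varphi$ by their conditional expectations one at a time.

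A face $\varphi\ne\varphi_0$ keeps a different index from $\varphi_0$ in some slot $t'$ with $\tau(t')\notin I$. Consider the subgroup of $C_\ell$ that translates by $H_{t'}$ the vertices having $\varphi_0$'s index in that slot, and fixes the other vertices. It is killed by $\varphi$, and $\varphi_0$ maps it onto $H_{t'}$.

Each $I'\in\mathcal S'$ contains some $j\notin I$, because $I$ is minimal. The generators of $\mathcal A^s_{\mathcal S'}$ coming from $I'$ are polynomials of degree $\le s$ along $K_j$.

Thus $\chi$ is $Z(\mathbf N)$-measurable for a list $\mathbf N$ of subgroups of $C_\ell$ whose image under $\varphi_0$ is a sublist of $\mathbf L$. Since $\|\psi\circ\varphi_0\|_{\mathbf N}=\|\psi\|_{\varphi_0(\mathbf N)}=0$, we are done. $\square$

Let $\xi_i$ be the tuple of those $\xi\circ\varphi$ that factor through $y_i$, and let $\nu(y_i)$ now denote its conditional law. Write $b=\beta(y,\xi_0,\dots,\xi_n)$, where $\beta$ is measurable for the product of $\mathcal X_n$ and the Borel sets. By the lemma, we may treat the $\xi_i$ as variables drawn independently from the laws $\nu(y_i)$. By hypothesis, $d\beta$ does not depend on them. Choose a Borel map $\Psi$ such that $\Psi(\nu,\cdot)$ pushes Lebesgue measure on $[0,1]$ forward to $\nu$.

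Suppose that $\beta$ does not depend on $\xi_0,\dots,\xi_{i-1}$. We shall subtract a coboundary to make it independent of $\xi_i$ as well. After $n+1$ such steps it is $\mathcal X_n$-measurable, and Lemma 5.1(1) completes the proof.

Choose $w,w'\in[0,1]$ and $h\in H_t$ generically. Let $\beta^\flat$ be $\beta$ with $\xi_i$ replaced by $\Psi(\nu(y_i),w)$, and put $\gamma=\beta-\beta^\flat$. Let $\pi_l$ delete the $l$-th point together with its variable.

Make the same replacement of $\xi_i$ in $d\beta=\sum_l(-1)^l\beta\circ\pi_l$. This does not change $d\beta$, and the terms with $l\le i$ do not involve $\xi_i$. Therefore
$$\sum_{l=i+1}^{n+1}(-1)^l\,\gamma\circ\pi_l=0.\tag{5.1}$$
If $i=n$, this says that $\gamma=0$, and we are done.

Otherwise, define a cochain $\theta$ of degree $n-1$ by specialising the last point of $\gamma$:
$$y_n=y_i+h,\qquad \xi_n=\Psi(\nu(y_n),w').$$
Under this specialisation, each generator of $\mathcal X_n$ becomes either a translate or an affine restriction of a generator, and so is $\mathcal X_{n-1}$-measurable. By Fubini, $\theta$ is a cochain of the same kind as $\beta$. It does not depend on $\xi_0,\dots,\xi_{i-1}$.

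Specialising the last point of (5.1) in the same way gives
$$\gamma=(-1)^n\sum_{l=i+1}^n(-1)^l\,\theta\circ\pi_l .$$
Consequently
$$\beta-(-1)^nd\theta=\beta^\flat-(-1)^n\sum_{l=0}^{i}(-1)^l\,\theta\circ\pi_l .$$
No term on the right depends on $\xi_0,\dots,\xi_i$. $\square$

## 6. The case of a single sum of subgroups

We now prove Proposition 4.4. For $\mathbf a$ supported in $A$, the elements of $\mathcal N$ of order $\le s$ are the $\mathcal Z^s(M_J)$-measurable functions. Let $K=\sum_{t\in A}H_t$. All the differentials act separately over each coset of $K$.

### 6.1. Reduction to one coset

Suppose the proposition is known when $G=K$. Let $db$ have order $\le s$, and fix an internal lift of $b$. There is a bounded $s'$ such that, over almost every coset, one can find an internal $b'$ and integers $n_1,n_2,\dots$ satisfying, for all $j$:

$(*_j)$ The cochain $b-db'$ is within $1/j$ in mean of a function of $n_j$ polynomials of degree $\le s'$ that vanish at a chosen base point.

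Fix $\varepsilon>0$. Outer measure is continuous along increasing unions. So we can fix $n_1,n_2,\dots$ successively in such a way that, for every $j$, the internal set of cosets admitting a solution of $(*_1),\dots,(*_j)$ has measure greater than $1-\varepsilon$.

By overspill this remains true for some infinite $j$. On the resulting set of cosets we choose $b'$ and the approximants internally. There $b-db'$ is $\mathcal Z^{s'}(M_J)$-measurable. Letting $\varepsilon\to0$ and gluing gives the general case.

### 6.2. Reduction to the bar complex

Assume $G=K$. Let $L=\prod_{t\in A}H_t$, and let $V$ be the kernel of the sum map $L\to G$. Then
$$C_{\mathbf a}=\Big(\prod_{t\in A}H_t^{a_t+1}\Big)\Big/V,$$
where $V$ is embedded diagonally.

The sum map need not split, but it has a polynomial section $\sigma$ of bounded degree. To see this, write $G$ as a direct sum of cyclic groups of prime power order, with generators $g_i$. Lift each $g_i$ to an element $\hat g_i$ whose order is a power of the same prime. Set $\sigma(\sum x_ig_i)=\sum x_i\hat g_i$ for $0\le x_i<\operatorname{ord}g_i$, and use fact (P3) of Appendix B. Subtracting the section from the identity gives a polynomial map $\pi:L\to V$ with $\pi(y+v)=\pi(y)+v$ for $v\in V$.

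Consider the groups
$$\Big(\prod_{t\in A}H_t^{a_t+1}\times V^{n+1}\Big)\Big/V,$$
with coordinates $(y_{t,i})$ and $(v_0,\dots,v_n)$. Let $\mathcal M$ assign to each of them either all measurable $\mathbb T$-valued functions, or those measurable with respect to some $\mathcal Z^s$ of the whole group. This gives a multicomplex.

- Its augmented rows in the $n$-direction are exact. To contract a given cocycle, insert the vertex $\pi((y_{t,0})_t)+v$ with $v\in V$ generic.
- Its augmented rows in the direction $t$ are exact. Here insert the vertex $(v_0)_t+y$ with $y\in H_t$ generic.

Both insertions are $V$-equivariant polynomial maps of bounded degree. By Theorem 2.2 and (P2), they preserve both choices of $\mathcal M$, with a bounded increase of order.

Hence $\mathcal M[A]$ has the same cohomology as the complex $\mathcal M(V^{n+1}/V)=\mathcal M(V^n)$, compatibly for the two choices. This is the cochain complex of the nerve $BV$ with trivial coefficients. So Proposition 4.4 follows from the next theorem.

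### 6.3. The cohomology of one group

**Theorem 6.1** (Third reduction). *Let $V$ be a group and let $b\in\mathcal F(V^n)$. If $db$ is $\mathcal Z^s(V^{n+1})$-measurable, then $b=db'+u$, where $u$ is $\mathcal Z^{s'}(V^n)$-measurable for a bounded $s'$.*

*Proof.* We may assume $n\ge1$. Put $c=db$, and let $\|\cdot\|$ denote the mean distance to $0$ in $\mathbb T$.

By Theorem 2.2 and (P1)–(P3), $c$ is measurable with respect to $\mathbb F_p$-valued polynomials of bounded degree $s_1$ on the Sylow subgroups of $V^{n+1}$. By Lemma B.1 there is an increasing sequence of regular complexes $X^{(j)}$ of degree $s_1$ carrying cochains within $\varepsilon2^{-j}$ of $c$. Here $\varepsilon>0$ is a small constant depending only on $n$.

The coboundaries of these cochains have norm $O(\varepsilon2^{-j})$. By Lemma A.1 we can correct them to exact cocycles $c_j$ on $X^{(j)}$ with $\|c-c_j\|=O(\varepsilon2^{-j})$. By the same lemma,
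$$c_{j+1}-c_j=du_j,\qquad\|u_j\|=O(2^{-j}),$$
with $u_j$ a cochain on $X^{(j+1)}$. So $c=c_1+d\sum_ju_j$.

By Lemma B.2, $c_1$ differs by a coboundary on $X^{(1)}$ from a polynomial cocycle $P$ of bounded degree. Altogether $c=P+du$, where $u$ is $\mathcal Z^{s_1}$-measurable.

Let $\tilde b$ be an internal lift of $b-u$. Then $P-d\tilde b$ is an exact internal cocycle of infinitesimal norm. By Lemma A.1 for $BV$ and transfer, we can change $\tilde b$ by a cochain of infinitesimal norm so that $d\tilde b=P$ everywhere. By Lemma B.2 for $BV$ and transfer, $\tilde b$ is a coboundary plus a polynomial of bounded degree. $\square$

This completes the proof of Theorems 2.4 and 1.3.

## 7. The ergodic theorem

We prove Theorem 1.5. For a system $X$, let $\mathrm{Abr}(X)$ be the factor generated by the phase polynomials in the statement. The systems with $X=\mathrm{Abr}(X)$ form a class closed under joinings and inverse limits. By Austin's theorem on sated extensions [A1, Part I, Theorem 3.11], we may therefore pass to an extension $(X,\mu)$ with the following property: a function orthogonal to $\mathrm{Abr}(X)$ is orthogonal to $\mathrm{Abr}(X')$ in every further extension $X'$.

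Let $|f|\le1$ and $\|f\|_{\mathbf H}>0$. It suffices to show that $f$ is not orthogonal to $\mathrm{Abr}(X)$.

Write $\Gamma$ as an increasing union of finite subgroups $\Gamma_j$. The seminorms along $(H_t\cap\Gamma_j)_t$ decrease to $\|f\|_{\mathbf H}$. Apply Theorem 1.3 to the functions $g\mapsto f(T_gx)$ on $\Gamma_j$. We obtain polynomials $P_{t,x}$ of degree $\le m$ along $H_t\cap\Gamma_j$, chosen measurably in $x$, with
$$\operatorname{Re}\int\mathbb E_{g\in\Gamma_j}f(T_gx)\,e\Big(-\sum_tP_{t,x}(g)\Big)\,d\mu(x)\ge c',$$
where $c'>0$ does not depend on $j$. Extend $P_{t,x}$ by zero to $\Gamma$.

Let $\lambda_j$ be the law of $(T_gx,(P_{t,x}(g+\cdot))_t)$ on $X\times(\mathbb T^\Gamma)^k$, where $x$ has law $\mu$ and $g$ is uniform in $\Gamma_j$. It is $\Gamma_j$-invariant and has first marginal $\mu$. A limit point of the $\lambda_j$ is an extension of $X$. In it, the functions $e(P_t(0))$ are phase polynomials of degree $\le m$ along $H_t$, and their product correlates with $f$. $\square$

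## Appendix A. Small cocycles

All simplicial sets here are finite in each degree. Call a simplicial map $Y\to X$ *uniform* if, for each $n\ge1$ and $i$, every relative filling problem for the horn $\Lambda^n_i$ has the same positive number $N_{n,i}$ of solutions. Call $X$ uniform if its map to a point is uniform.

Uniform maps are preserved by composition, by pullback, and by restriction to a connected component of the source. The nerve of a finite group is uniform. So is a principal bundle projection whose fibre is a finite simplicial abelian group, since the fillers form a coset of a fixed subgroup.

Give each level the normalised counting measure. The inclusion of a vertex or a face in a simplex is a composite of horn fillings, so the face maps of a uniform complex preserve measure. A uniform map onto a connected complex also preserves measure. Indeed, counting the lifts of a degenerate edge gives $N_{1,0}=N_{1,1}$, and counting the lifts of any edge then shows that all vertex fibres have the same size.

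**Lemma A.1** (Uniform stability). *For each $n\ge1$ there is $C_n$ with the following property. On any connected uniform complex $X$, every $\mathbb T$-valued $n$-cocycle $c$ with $\|c\|\le1/C_n$ equals $db$ for some $b$ with $\|b\|\le C_n\|c\|$.*

*Proof.* We induct on $n$. Call a quantity *small* if it is $O_n(\|c\|)$.

For a vertex $*$, let $P_\ell$ be the set of $(\ell+1)$-simplices starting at $*$. These form a connected simplicial set $P$. Deleting $*$ is a uniform map $P\to X$, because its filling problems are horn filling problems in $X$. The cocycle $c$ defines an $(n-1)$-cochain $b_0$ on $P$ whose coboundary is the pullback of $c$. By averaging, choose $*$ so that $\|b_0\|\le\|c\|$.

Let $Y^j$ be the fibre product of $j+1$ copies of $P$ over $X$, and let $\delta$ be the Čech differential. Each component of $Y^j$ is uniform, and each projection maps it onto a component of $Y^{j-1}$ preserving measure. So if a cochain is small on *every* component of $Y^{j-1}$, its image under $\delta$ is small on *every* component of $Y^j$.

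For $1\le j<n$, the inductive hypothesis therefore gives cochains $b_j$ of degree $n-1-j$ on $Y^j$, small on every component, with $db_j=\delta b_{j-1}$.

The $0$-cochain $\gamma=\delta b_{n-1}$ is constant on components, so it is pointwise small. Its small real lift is a $\delta$-cocycle. Averaging this lift over the first coordinate gives a small function $\beta$ on the vertices of $Y^{n-1}$ with $\delta\beta=\gamma$. The function $\beta$ is constant on components, since each component of $Y^n$ has vertex fibres of constant size. Subtracting $\beta$ from $b_{n-1}$, we may assume $\delta b_{n-1}=0$.

From now on we use the mean over all components. Suppose $\delta b_j=0$ with $j\ge1$. Substituting a random section of $P\to X$, in the relevant degree, into the first coordinate gives $b_j=\delta u$ with $\|u\|\le\|b_j\|$. Replace $b_{j-1}$ by $b_{j-1}-du$. This keeps its coboundary and its smallness, and makes $\delta b_{j-1}=0$.

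Eventually $\delta b_0=0$, so $b_0$ descends to the required cochain on $X$. $\square$

## Appendix B. Polynomial algebra in bounded exponent

We use the following standard facts about polynomial maps between abelian groups.

- **(P1)** If the domain is killed by $q$, $\deg P\le D$ and $P(0)=0$, then $q^DP=0$. The $p$-primary part of $P$ factors through the Sylow $p$-subgroup.
- **(P2)** The degree of a composite is at most the product of the degrees.
- **(P3)** Every map between abelian $p$-groups of bounded order is a polynomial of bounded degree.
- **(P4)** A nonzero polynomial of degree $\le D$ is nonzero on a set of measure at least $2^{-D-1}$.

### B.1. Regular complexes

Let $V$ be a limit $p$-group. A *system of degree $s$* consists of finite-dimensional spaces
$$\mathbb F_p=\mathcal V_0(n)\subset\dots\subset\mathcal V_s(n)\qquad(n\ge0)$$
of polynomials $V^n\to\mathbb F_p$. We require that elements of $\mathcal V_j$ have degree $\le j$, and that each $\mathcal V_j$ be closed under substitutions by integer matrices. Any finite set of polynomials of degree $\le s$ lies in a system.

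Let $\mathcal R_j(n)$ be the ring of $\mathbb F_p$-valued functions of $\mathcal V_j(n)$. Call $P$ *biased* if $\mathbb E\,e(P/p)\ne0$. The system is *regular* if every $P\in\mathcal V_j(n)$ that differs from a biased polynomial by a polynomial of degree $<j$ lies in $\mathcal R_{j-1}(n)$.

For a regular system, let $X_n$ be the set of joint values of $\mathcal V_s(n)$ on $V^n$. By (P3) and (P4), each of these values has positive measure. By Fourier analysis, given $\mathcal V_{j-1}(n)$, the values of $\mathcal V_j(n)$ are uniformly distributed on a coset of the dual of
$$W_j(n)=\mathcal V_j(n)/(\mathcal V_j(n)\cap\mathcal R_{j-1}(n)).$$
So $X$ is a simplicial quotient of $BV$ and a tower of principal bundles. It is connected and uniform, and Loeb measure pushes forward to its counting measure.

For a general group $V$, a *regular complex* is a product of such complexes, one for each Sylow subgroup.

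**Lemma B.1** (Regularisation). *Every system of degree $s$ is contained in a regular one of degree $s$.*

*Proof.* We first show that regular systems are closed under averaging: if $\phi(y,z)$ is a function of $\mathcal V_j(n+n')$, then $\mathbb E_z\phi(y,z)$ is almost everywhere a function of $\mathcal V_j(n)$.

Induct on $j$, and take $\phi=e(P/p)$. Put $P'=P(y,z)-P(y,0)$. If $P'\in\mathcal R_{j-1}$, use the inductive hypothesis. Otherwise $P'(y,z)-P'(y,z')$ is not in $\mathcal R_{j-1}$, as we see by setting $z'=0$. It is then unbiased, so $\mathbb E_ze(P'/p)=0$ almost everywhere.

Now induct on $s$. We claim that a biased polynomial $P$ of degree $\le s$ is a function of finitely many polynomials of degree $<s$. The identity
$$\mathbb E_he(\partial_hP(x)/p)=e(-P(x)/p)\,\mathbb E\,e(P/p)$$
shows that $P$ is measurable with respect to such polynomials. So, off a set of measure $2^{-s-2}$, it agrees with a function $\Phi$ of a system of degree $s-1$, which we may take to be regular. For every $x$,
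$$P(x)=-\sum_{\omega\in\{0,1\}^{s+1}\setminus0}(-1)^{|\omega|}\Phi(x+\omega\cdot h)$$
holds for more than half of all $h$. By closure under averaging, $P$ is almost everywhere a function of that system, and by (P4) it is so everywhere. This proves the claim.

The elements of $\mathcal V_s(n)$ that are functions of finitely many polynomials of degree $<s$ form a subspace, stable under substitutions. A polynomial of degree $\le s$ on $V^n$ is an integer combination of its restrictions to at most $s$ of the variables. So these subspaces are generated, under substitutions, by the one with $n=s$.

Adjoin to $\mathcal V_{s-1}$ finitely many polynomials of degree $<s$ that express a basis of that subspace. Enlarge the result to a regular system $\mathcal V'$ of degree $s-1$, and put $\mathcal V'_s=\mathcal V_s+\mathcal V'_{s-1}$. By the claim, this system is regular. $\square$

### B.2. Polynomial representatives

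**Lemma B.2.** *Let $X$ be either $BV$ for a finite group $V$ killed by $q$, or a regular complex of degree $s$. Let $b$ be a $\mathbb T$-valued $n$-cochain on $X$, with $n\ge1$, such that $db$ is a polynomial of degree $\le D$ on $V^{n+1}$. Then $b=db'+P$ for cochains $b',P$ on $X$, where $P$ is a polynomial whose degree is bounded in terms of $q,s,n,D$.*

*Proof. Step 1: reduction to $\mathbb F_p$.* Subtracting a constant, assume $b(0)=0$. The reduced chain groups $\mathbb Z[V^j]/\mathbb Z[0]$ are projective functors of $V$. Their homology is $\bigoplus_pH_j(V_p,\mathbb Z)$, where $V_p$ is the Sylow subgroup, and it is killed by $q$.

Let $\pi_p$ be pullback by the projection onto $V_p$. By the method of acyclic models there are natural operators $\eta,\eta_p$ and a bounded $l$ such that, in degrees $\le n$,
$$1-\sum_p\pi_p=d\eta+\eta d,\qquad p^l\pi_p=d\eta_p+\eta_pd .$$
The outputs of $\eta_p$ may be taken to factor through $V_p$. Natural operators are integer combinations of matrix substitutions. So they act on cochains on $X$ and do not increase degrees of polynomials.

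Choose a $p^l$-th root of $\eta_pb$ factoring through $V_p$ and $X$, and subtract its coboundary from $\pi_pb$. Call the result $b_p$. Then $p^lb_p=\eta_pdb$, so by (P1) $b_p$ is killed by a bounded power of $p$. Also $b-\sum b_p$ is a coboundary plus a polynomial of degree $\le D$.

We may thus assume that $V$ is a $p$-group and that $b$ takes values in $\mathbb Z/p^{l'}\mathbb Z$ with $l'$ bounded. Reducing modulo $p$, lifting by (P2) and (P3), and inducting on $l'$, we may assume that $b$ is $\mathbb F_p$-valued.

We shall use the following consequence of the Eilenberg–Zilber and Künneth theorems. A tensor product of more than $n$ cosimplicial vector spaces, each vanishing in degree $0$, has no cohomology in degrees $\le n$.

*Step 2: the case $X=BV$.* Write $V$ as a product of cyclic groups $V_i$. The cochains split as $\bigoplus_S\bigotimes_{i\in S}\bar{\mathcal R}_i$, where $\bar{\mathcal R}_i$ consists of the cochains on $BV_i$ that vanish at $0$. A polynomial of degree $\le D$ has no component with $|S|>D$.

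So the components of $b$ with $|S|>\max(n,D)$ are cocycles, and hence coboundaries. The other components have bounded degree by (P3).

*Step 3: regular complexes.* We induct on $s$, proving the lemma in all degrees up to $n$; the case $s=0$ is trivial. Put $\mathcal R=\mathcal R_s$, $\mathcal R'=\mathcal R_{s-1}$ and $W=W_s$. Filter $\mathcal R$ by degree in $\mathcal V_s$ over $\mathcal R'$. The $j$-th graded piece is $\mathcal R'\otimes S^jW$, where $S^j$ is the symmetric power modulo $p$-th powers. We need two facts.

(a) *$S^jW$ has no cohomology in degrees $\le n$ once $j>j_0(n,p)$.*

By the Dold–Kan theorem, $W$ is a direct sum of cosimplicial spaces $W^\alpha$, each vanishing in degree $0$ and of bounded dimension in degrees $\le n$. Thus $S^jW$ is a direct sum of products $\bigotimes_\alpha S^{j_\alpha}W^\alpha$. In a product that is nonzero in some degree $\le n$, each $j_\alpha$ is bounded. For large $j$, more than $n$ of the $j_\alpha$ are then positive.

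(b) *If $\Phi$ lies in the $j$-th filtered piece and has degree $\le D$ as a polynomial on the group, then its leading term lies in $\mathcal R'_{\le D}\otimes S^jW$, and vanishes if $j>D$.* Here $\mathcal R'_{\le D}$ denotes the elements of $\mathcal R'$ of degree $\le D$.

Let $u$ be a linear functional on $W$, in the relevant degree. Extend it by zero on all polynomials of degree $<s$. By regularity, the substitution $P\mapsto P+u(P)$ preserves the joint law of these polynomials and those of $\mathcal V_s$. It therefore defines an automorphism $V_u$ of the ring they generate.

This automorphism fixes constants, and it commutes with translations because $\partial_hP$ has degree $<s$. Hence $V_u-1$ lowers the degree of a polynomial by at least one. The leading coefficients of $\Phi$ are nonzero multiples of $j$-fold differences of this kind, which proves (b).

Now descend through the filtration. While $j>\max(j_0,D)$, the leading term of $b$ is a cocycle by (b), and a coboundary by (a). So we can remove it without changing $db$.

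Only boundedly many values of $j$ remain. For each of them, (b) shows that the leading term of $b$ has coboundary in $\mathcal R'_{\le D}\otimes S^jW$. By the inductive hypothesis, there is a bounded $D'$ such that
$$\mathcal R'/\mathcal R'_{\le D}\to\mathcal R'/\mathcal R'_{\le D'}$$
vanishes on cohomology in degrees $\le n$. By the Künneth theorem this remains true after tensoring with $S^jW$.

So the leading term is a coboundary plus an element of $\mathcal R'_{\le D'}\otimes S^jW$. The latter lifts to a polynomial of degree $\le D'+js$. Subtract both, increase $D$ accordingly, and continue with $j-1$. $\square$
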